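# Periodic Orbits in Rotated Families of Generalized Interval Exchanges

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $T$ be a generalized interval exchange of the circle whose branches are $C^2$, or more generally such that $\log T'$ has bounded variation. We show that $x\mapsto T(x)+t$ has a periodic orbit for a dense set of $t$. No condition is imposed on the combinatorics, and $T$ need not be onto. This was proved by Masur for isometric branches and by Boulanger, Ghazouani and Tahar for affine branches; the latter singled out the nonlinear case as open. The proof follows a succession of saddle connections along the horocycle flow.

## 1. Introduction

### 1.1 Generalized Interval Exchanges and Their Suspensions

Let $S=\mathbb R/\mathbb Z$, and let $\Sigma\subset S$ consist of $d\ge1$ points. A *generalized interval exchange* is an injective map $T:S\setminus\Sigma\to S$ that is continuous and orientation preserving on each arc of $S\setminus\Sigma$. One usually asks that the image omit only finitely many points, but we allow it to omit intervals as well.

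We say that $T$ is of *Denjoy class* if each branch is absolutely continuous and $\log T'$ agrees almost everywhere with a function of bounded variation. This holds whenever the branches extend to $C^2$ diffeomorphisms of the closed arcs. Such maps arise as return maps of flows on surfaces; see [MMY12].

The *rotated family* of $T$ is
$$T_t(x)=T(x)+t \pmod 1 .$$
A *periodic orbit* of $T_t$ always means one that avoids $\Sigma$.

The whole family lives on one surface. Glue the top of the cylinder $S\times[0,1]$ to its bottom by $T$. Then $T_t$ is the return map of the straight lines $dx/dy=t$ to the top circle, and changing $t$ amounts to shearing the surface by the horocycle flow. For a bijection with isometric branches this is a translation surface. For a bijection with affine branches it is a dilation surface.

### 1.2 Periodic Orbits in One-Parameter Families

If $T$ is a circle homeomorphism, the rotation number shows that $T_t$ has a periodic orbit for a dense set of $t$. In the presence of discontinuities, increasing $t$ may drive an orbit into $\Sigma$ before it closes up. This alternative already appears in the work of Peixoto [Pei62], and it is the main obstacle to the $C^r$ closing lemma for flows on orientable surfaces.

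Gutierrez [Gut00] overcame it for a full measure class of combinatorial types, and Gutierrez and Pires [GP09] did so under a contraction hypothesis. Carroll [Car92] showed that such twist perturbations can fail to close a recurrent orbit of a flow with infinitely many singularities.

Two results hold for every combinatorial type. Masur [Mas86] proved that closed geodesics on a translation surface occur in a dense set of directions, which covers isometric branches. Boulanger, Ghazouani and Tahar extended this to dilation surfaces, and deduced the density of periodic parameters for affine branches [BGT21, Cor. 1.2]. Both proofs study degenerations in a finite-dimensional moduli space. Directly after their corollary, the authors of [BGT21] raise the corresponding problem for generalized interval exchanges, and remark that it seems beyond the available methods.

### 1.3 The Main Theorem

**Theorem 1.1.** *Let $T$ be a generalized interval exchange of Denjoy class. Then every interval of parameters contains a $t$ for which $T_t$ has a periodic orbit.*

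Call $T$ *minimal* if every sequence satisfying $x_{n+1}\in\{T(x_n^-),T(x_n^+)\}$ for all $n\ge0$ is dense in $S$. For such maps we obtain a closing lemma in which the only perturbation is a rotation in a prescribed direction.

**Corollary 1.2.** *Let $T$ be minimal and of Denjoy class. For every $\epsilon>0$ there is $t\in(0,\epsilon)$ such that $T_t$ has an $\epsilon$-dense periodic orbit.*

**Motivation.** Aulicino, Masur, Pan and Su [AMPS26] count saddle connections that avoid a slit on a hyperelliptic translation surface. Building on [NPS20], they move along the horocycle flow and use the first singularity seen from the slit to produce new saddle connections. One of these becomes the next slit, at a much larger length scale, and the succession ends after boundedly many steps.

We use the same scheme. In [AMPS26] the hyperelliptic involution allows one to cut the surface at each step. Here nothing is cut, and we arrange instead that each saddle connection is negligible at all later scales. The idea of making more and more saddle connections negligible until a cylinder appears is due to Smillie [Smi00] and was made quantitative by Vorobets [Vor05]. Our distortion estimate is the classical one of Denjoy [Den32]. The main new ingredient is Proposition 5.1, which takes the place of the area arguments available on translation surfaces.

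**Further discussion.** The regularity assumption enters only through Lemmas 3.2 and 3.3. We do not know whether Theorem 1.1 holds for branches that are merely $C^1$, or that have power-law singularities at their endpoints.

### Organization of the Paper

Section 2 describes the argument informally. Section 3 sets up the geometry and proves the distortion estimate. Section 4 defines absorption of a discontinuity and shows that it cannot be repeated. Section 5 produces absorptions in every interval of parameters, and Section 6 proves Theorem 1.1 and Corollary 1.2. No result from the literature is used in the proofs.

## 2. A Heuristic

Issue a pencil of straight lines from a point, with slopes in a given interval. If there are no periodic orbits, the pencil must meet a discontinuity $\sigma$, say at slope $\theta$. Now keep only the slopes slightly larger than $\theta$.

On a translation surface, this thinner pencil travels much farther than the distance to $\sigma$. Seen from its far end, the apex and $\sigma$ are almost the same point, because the rays from $\sigma$ merge into the pencil. We say that $\sigma$ has been absorbed. We then repeat the construction inside the thinner pencil. If the same discontinuity is absorbed twice, a pencil overlaps itself and therefore contains a closed orbit. Since $\Sigma$ is finite, this must happen.

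For a nonlinear map, the distance travelled along an orbit is measured by $\sum_k 1/(T_t^k)'(x)$. This sum can stay bounded, so a thinner pencil need not travel much farther. In that case many discontinuities are met at nearly the same distance, just above the large empty region swept out by the pencil. We then reverse time, and one of these discontinuities absorbs another in the backward direction. Thus every step produces an absorption in one of the two directions.

## 3. Preliminaries on Corridors

### 3.1 The Geometry of Corridors

Let $\tilde\Sigma\subset\mathbb R$ be the lift of $\Sigma$. A *gate* is a component of $\mathbb R\setminus\tilde\Sigma$. Lift $T$ to a map $F:\mathbb R\setminus\tilde\Sigma\to\mathbb R$ that is continuous on each gate and satisfies $F(x+1)=F(x)+1$. This map is injective. For each gate $I$, extend $F|_I$ to an increasing homeomorphism $F_I$ of $\mathbb R$, with slope one outside $I$.

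**Definition 1.** A *corridor* is a sequence of gates $I_i=(a_i,b_i)$ indexed by consecutive integers. The points $(i,a_i)$ and $(i,b_i)$ are its *left* and *right posts*. A *line of slope $t$* in the corridor is a left-continuous function $x(y)$ of a real variable $y$, called the *level*, such that
$$\frac{dx}{dy}=t\ \text{ between integer levels},\qquad x(i^+)=F_{I_i}(x(i)).$$
The line is *admissible* on a set of levels if $x(i)\in[a_i,b_i]$ for every integer $i$ in that set. It is *regular* there if $x(i)\in(a_i,b_i)$.

**Lemma 3.1.** *In any corridor the following hold.*

1. *Two points at different levels lie on a unique line.*
2. *Distinct lines of equal slope keep their order. If $x,x'$ have slopes $t<t'$, then $x'-x$ vanishes at most once. It is negative below a zero and positive above it, and it changes sign only at a zero.*
3. *If one line is to the right of another at two levels, then it is so at all intermediate levels. This holds for weak and for strict inequalities.*

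*Proof.* The difference $x'-x$ has derivative $t'-t$ between integer levels, and the maps $F_{I_i}$ preserve its sign. This gives (2), and (3) follows. For (1), the position at the upper level of a line through the lower point is a continuous, strictly increasing function of the slope, unbounded in both directions. ∎

A *ray* is the part of a line strictly above, or strictly below, a point called its *apex*. A *pencil* is a family of rays with a common apex and direction, whose slopes fill an interval. Suppose this interval has length at most $1$. Gates and their images have length at most $1$, so the pencil has width at most $2$ as long as it is regular. For an upward pencil the same bound holds at the first level where regularity fails.

If a line of slope $t$ is regular, then the points $x(i)$ project to an orbit segment of $T_t$. We record two consequences.

- A line that is regular on $[y,y+p]$, where $p\ge 1$ is an integer and $x(y+p)-x(y)\in\mathbb Z$, gives a periodic orbit.
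- Call two posts *equivalent* if they are on the same side and their positions agree modulo $1$. Rays from equivalent posts with the same slope and direction agree, up to integer shifts of level and position, for as long as both are regular. This is true even in different corridors. For downward rays it follows from the injectivity of $T$.

### 3.2 Distortion

We prove Theorem 1.1 by contradiction. After replacing $T$ by some $T_{t_0}$, we may make the following assumption, which stays in force until the theorem is proved.

**Standing Assumption.** *There is $\rho\in(0,1/2)$ such that $T_t$ has no periodic orbit for $|t|<2\rho$.*

A *window* is a closed interval $J\subset[-\rho,\rho]$ of positive length. Take $T'$ to be right-continuous, let $V$ be the sum of the variations of $\log T'$ on the arcs, and put
$$L=\max(1,\sup T'),\qquad M=1+L/\rho,\qquad D=e^{4MV}.$$

**Lemma 3.2.** *Let $x\le x'$ be admissible lines on an interval of levels, and suppose the slope of $x$ lies in $[-\rho,\rho]$. Then each point of $S$ belongs to the projections of at most $M$ of the intervals $(x(i),x'(i))$.*

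*Proof.* Suppose a point has lifts $z_i\in(x(i),x'(i))$ and $z_j\in(x(j),x'(j))$, where $i<j$. The numbers $z_i-x(i)$ and $z_j-x(j)$ lie in $(0,1)$, so it suffices to show that they differ by at least $\rho/L$.

If they do not, move $z_i$ and $z_j$ to the left by the same amount until both numbers lie in $(0,\rho/L)$. The line $z$ from $(i,z_i)$ to $(j,z_j)$ is strictly between $x$ and $x'$ by Lemma 3.1. Hence it is regular and gives a periodic orbit.

Let $t$ and $s$ be the slopes of $z$ and $x$. If $t\ge s$, then $t-s\le z_j-x(j)<\rho$. If $t<s$, then $z-x$ is less than $\rho$ just above level $i$, and it stays positive while decreasing at rate $s-t$ for one unit. So $s-t<\rho$. In both cases $|t|<2\rho$, which contradicts the Standing Assumption. ∎

An upward pencil with slopes in a window $J$, starting at an integer level, has width at least $|J|$ at each later integer level. By Lemma 3.2, *it can be regular for at most $M/|J|$ levels.*

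Fix a regular *reference line* $x^*$ with slope in $[-\rho,\rho]$, defined on a bounded interval of levels. Put
$$\Lambda(y)=\prod_{i<y}T'(x^*(i)),\qquad Y(y)=\int^y\frac{dy'}{\Lambda(y')},$$
where the product and the integral start at the bottom of that interval. The function $Y$ is continuous and strictly increasing. We call it the *height*.

**Lemma 3.3.** *Let $x,x'$ be lines in the corridor of $x^*$, with slopes $t,t'\in[-\rho,\rho]$, that are admissible on $[y_1,y_2]$. Put $g=(x'-x)/\Lambda$. Then*
$$g(y_2)=A\,g(y_1)+A'\,(t'-t)\bigl(Y(y_2)-Y(y_1)\bigr)\quad\text{for some }A,A'\in[D^{-1},D].\tag{1}$$

*Proof.* Between integer levels, $dg=(t'-t)\,dY$. At an integer level $i$, the function $g$ is multiplied by a factor $c_i$, equal to the mean of $T'$ between $x(i)$ and $x'(i)$ divided by $T'(x^*(i))$. We take $c_i=1$ if $x(i)=x'(i)$.

Thus $|\log c_i|$ is at most the variation of $\log T'$ on the two half-open intervals joining $x^*(i)$ to $x(i)$ and to $x'(i)$. Each of $x,x'$ crosses $x^*$ at most once, so Lemma 3.2 shows that these intervals cover $S$ at most $4M$ times. Therefore $\sum_i|\log c_i|\le4MV$, and every product of consecutive $c_i$ lies in $[D^{-1},D]$. Integrating gives (1). ∎

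### 3.3 Notation and Conventions

- The *distance* between two lines at a given level is $|g|$. The word *width* refers to ordinary length.
- We write $P\lesssim Q$ if $P\le CQ$ for a constant $C$ depending only on $D$.
- We use (1) in two ways. The distance between admissible lines of equal slope is constant up to a bounded factor. The distance between admissible lines that meet is comparable to the difference of their slopes times the difference in height from the meeting point.
- We fix $\epsilon_0=\rho/(10D^2)$.

## 4. Absorbed Discontinuities

In this section the rays may point upward or downward, and "beyond" refers to their direction.

**Definition 2.** Let $P$ be an apex, and let $\sigma$ be a post at a level strictly beyond it. Denote by $r^t$ and $s^t$ the rays of slope $t$ from $P$ and from $\sigma$. We say that $P$ *absorbs $\sigma$ over the window $J$ with precision $\kappa$* if there is a real level $n$ strictly beyond $\sigma$ such that:

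- (a) for all $t\in J$, the rays $r^t$ and $s^t$ are regular as far as level $n$;
- (b) whenever $t\pm\kappa\in J$, the point $s^t(n)$ lies between $r^{t-\kappa}(n)$ and $r^{t+\kappa}(n)$.

The property persists if $J$ is shrunk or $\kappa$ is increased. By Lemma 3.1, the ray $s^t$ in (b) stays between $r^{t-\kappa}$ and $r^{t+\kappa}$ at all levels beyond $n$, in any continuation of the corridor.

**Lemma 4.1.** *A post cannot absorb an equivalent post over $J$ with precision $\kappa\le\epsilon_0|J|$.*

*Proof.* We treat upward rays. The downward case is identical, with $n+p$ in place of $n-p$.

Let the levels of the two posts differ by $p$, and let $t$ be the midpoint of $J$. Since the posts are equivalent, $s^t(n)\equiv r^t(n-p)\pmod 1$. Let $z$ be the line from $(n-p,r^t(n-p))$ to $(n,s^t(n))$. Both endpoints lie between the regular rays $r^{t-\kappa}$ and $r^{t+\kappa}$. By Lemma 3.1 so does the whole segment, and $z$ gives a periodic orbit.

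It remains to bound its slope $t'$. The pencil over $J$ has width at most $2$. By (1), the pencil over $[t-\kappa,t+\kappa]$ has width at most $4D^2\epsilon_0$. The interval $[n-p,n]$ contains an open interval of length $1/2$ free of integers, on which $|z-r^t|$ grows at rate $|t'-t|$. Hence $|t'-t|\le8D^2\epsilon_0<\rho$, which contradicts the Standing Assumption. ∎

Let $B$ be the upward apex at level $0$ whose rays begin with $r^t(y)=ty$ for $0<y\le1$. The absorptions constructed in Section 5 will have as apex either $B$ or a post with downward rays. The *type* of such an absorption consists of the apex, taken up to equivalence if it is a post, together with the class of the absorbed post. There are at most $2d(2d+1)$ types.

**Definition 3.** Let $J'\subset J$ be windows. An absorption of $\sigma$ by $P$ over $J'$ is *fresh for $J$* if, for some $t\in J$, the ray $r^t$ fails to be regular in its corridor at or before the level of $\sigma$.

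**Lemma 4.2.** *Let $J'\subset J$ be windows, and let $\kappa\le\epsilon_0|J'|/4$. There cannot be two absorptions of the same type and of precision $\kappa$, the first over $J$, and the second over $J'$ and fresh for $J$.*

*Proof.* Suppose there are. After integer shifts, they have the same apex $P$. Let $\sigma,\sigma'$ be the absorbed posts, with rays $s^t,s'^t$, and let $n,n'$ be the levels from Definition 2.

The rays $r^t$ with $t\in J'$ are regular in both corridors, so the corridors agree as far as the nearer of $n$ and $n'$. All rays $r^t$ with $t\in J$ are regular as far as $n$. Freshness therefore forces $\sigma'$ to lie beyond level $n$, and in particular beyond $\sigma$. We work in the second corridor.

Let $J''$ be the middle half of $J'$. We claim that $\sigma$ absorbs $\sigma'$ over $J''$ with precision $2\kappa$.

For $t\in J''$, the ray $s^t$ is regular as far as $n$. Beyond $n$ it lies between $r^{t-\kappa}$ and $r^{t+\kappa}$, which are regular as far as $n'$ because $t\pm\kappa\in J'$. This proves (a).

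Now suppose $t\pm2\kappa\in J''$. At level $n'$, the ray $s^{t-2\kappa}$ lies between $r^{t-3\kappa}$ and $r^{t-\kappa}$, and the ray $s^{t+2\kappa}$ lies between $r^{t+\kappa}$ and $r^{t+3\kappa}$. Since $s'^t$ lies between $r^{t-\kappa}$ and $r^{t+\kappa}$, this proves (b).

The posts $\sigma$ and $\sigma'$ are equivalent and $2\kappa\le\epsilon_0|J''|$. This contradicts Lemma 4.1. ∎

## 5. Producing Absorptions

**Proposition 5.1.** *For every $\epsilon\in(0,\epsilon_0]$ there is $c(\epsilon)\in(0,1)$ with the following property. Every window $J$ contains a window $J'$, with $|J'|\ge c(\epsilon)|J|$, over which there is an absorption of precision $\epsilon|J'|$ that is fresh for $J$. Its apex is either $B$ or a post with downward rays.*

*Proof.* We first follow the pencil from $B$ past a long succession of posts. If the height grows by a large factor (Case I), then $B$ absorbs a post. Otherwise many posts have almost the same height (Case II), and we use downward rays.

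Let $K$ be an integer, sufficiently large in terms of $D$ and $\epsilon$, and put $N=(3d+2)K^3$. Throughout the proof, $r^t$ is the ray of slope $t$ from $B$.

**The First Post.** Follow the pencil from $B$ with slopes in the middle third of $J$. As long as it avoids $\tilde\Sigma$, it passes through a single gate at each integer level. By the remark after Lemma 3.2, it meets $\tilde\Sigma$ at a first level $h$.

Its width there is at most $2$, so at most $3d$ of its rays meet $\tilde\Sigma$. Their slopes cut the middle third into at most $4d$ intervals. The longest has one of these slopes, say $\theta$, as an endpoint. The reflection $(x,t)\mapsto(-x,-t)$ preserves all our hypotheses and definitions, so we may assume that $\theta$ is its left endpoint.

Put $\delta=|J|/(20d)$. Then $[\theta-\delta,\theta+\delta]\subset J$. The rays with slopes in $(\theta,\theta+\delta]$ are regular up to level $h$ in a common corridor, and $r^\theta$ passes through the left post $(h,a_h)$.

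**A Succession of Posts.** We define nested windows $W_k=\theta+[\alpha_k,\beta_k]$ and increasing levels $n_k$, for $0\le k\le N$, such that the rays with slopes in $W_k$ are regular up to level $n_k$. Start with
$$n_0=h,\qquad\beta_0=\delta,\qquad\log(\beta_0/\alpha_0)=3(12d)^N\log K .$$

Given $W_{k-1}$, let $n_k$ be the first level at which its pencil meets $\tilde\Sigma$. The slopes of the rays that meet $\tilde\Sigma$ cut $W_{k-1}$ into at most $4d$ intervals. Choose the longest in the coordinate $\log(t-\theta)$, and let $W_k$ be its middle third in that coordinate. Each step divides the logarithmic length by at most $12d$, so
$$\beta_k\le\beta_{k-1}/K^3\quad(1\le k\le N),\qquad\alpha_N\le\beta_N/K^3.\tag{2}$$

We work in the corridor followed by the pencil over $W_N$, with reference line $r^*=r^{\theta+\alpha_N}$. One endpoint $\theta+\xi_k$ of the interval chosen at step $k$ is the slope of a ray meeting $\tilde\Sigma$. Thus $r^{\theta+\xi_k}$ is admissible up to level $n_k$, where it passes through a post $p_k$. We have $\alpha_{k-1}\le\xi_k\le\beta_{k-1}$. If $p_k$ is a left post, then also $\xi_k\le\alpha_N$.

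The window $J'$ found below will have length at least $\alpha_0/4$. This suffices, because $\alpha_0/|J|$ depends only on $d$ and $K$.

**Case I: $Y(n_N)\ge K\,Y(h)$.**

Put $t_0=\theta+\beta_N/4$ and $J'=\theta+[\beta_N/2,\beta_N]$. Among the lines of slope $t_0$ through the left posts at levels in $[h,n_N]$, let $z$ be the rightmost. Let $\sigma=(m,a_m)$ be one of these posts lying on $z$. The line $z$ is to the left of $r^{t_0}$, so it is admissible on $[h,n_N]$.

At level $h$, the line $z$ lies between $r^\theta$ and $r^{t_0}$. By (1), its distance from $r^{t_0}$ is $\lesssim\beta_NY(h)$ at level $h$, and hence also at level $m$. On the other hand $a_m<r^*(m)$, so that distance at level $m$ is $\gtrsim\beta_NY(m)$. We conclude that
$$Y(m)\lesssim Y(h).$$
In particular $m<n_N$.

For $t\in J'$, the upward ray $s^t$ from $\sigma$ lies strictly between $z$ and $r^t$. It is therefore regular up to level $n_N$. Its distance from $r^t$ is $\lesssim\beta_NY(h)$ at level $m$, and hence at level $n_N$.

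Let $\kappa=\epsilon|J'|$. If $t\pm\kappa\in J'$, then the distance from $r^t$ to $r^{t\pm\kappa}$ at level $n_N$ is $\gtrsim\epsilon\beta_NK\,Y(h)$. Since $K$ is large, $B$ absorbs $\sigma$ over $J'$ with precision $\kappa$. The absorption is fresh for $J$, because $r^\theta$ meets a post at level $h\le m$.

**Case II: $Y(n_N)<K\,Y(h)$.**

Divide the $N$ steps into $K^3$ blocks of $3d+2$ steps. On one block, running from $k_0$ to $k_1=k_0+3d+2$, the height increases by at most $Y(h)/K^2$. Put
$$u=n_{k_0},\qquad H=Y(u),\qquad\beta=\beta_{k_0},$$
and let $y_0<u$ be the real level with $Y(y_0)=H/2$. Then
$$Y(n_{k_1})-Y(u)\le H/K^2.\tag{3}$$
Say that a line $z$ has *foot* $\zeta$ if $\zeta\in[\alpha_{k_0},\beta]$ and $z(u)=r^{\theta+\zeta}(u)$. We need three observations.

**(A)** *Suppose $r^{\theta+\xi}$ and $r^{\theta+\gamma}$ are admissible up to a level $n\in[u,n_{k_1}]$, where $\gamma\le\delta$, $\xi>0$, $\eta\ge0$ and $\xi+\eta\lesssim\gamma/K$. Then the downward ray of slope $\theta-\eta$ from $(n,r^{\theta+\xi}(n))$ stays strictly between these two rays down to level $y_0$.*

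Indeed, it is to the right of $r^{\theta+\xi}$. As long as it remains between the two rays it is admissible, and (1) shows that its distance from $r^{\theta+\xi}$ is $\lesssim\gamma H/K$. The distance between the two rays is $\gtrsim\gamma H$ on $[y_0,n]$, so it cannot reach $r^{\theta+\gamma}$.

**(B)** *Suppose a line $z$ of slope $\theta-\eta$ meets $r^{\theta+\xi}$ at a level $n\in[u,n_{k_1}]$, and both are admissible on $[u,n]$. If $\xi\ge\alpha_{k_0}$, $\eta\ge0$ and $\xi+\eta\lesssim\beta/K$, then $z$ has a foot $\zeta\lesssim\xi+\eta/K^2$.*

Indeed, by (1) and (3), the line $z$ is weakly to the right of $r^{\theta+\xi}$ at level $u$, at distance $\lesssim(\xi+\eta)H/K^2$. For $\zeta\in[\xi,\beta]$, the distance from $r^{\theta+\xi}$ to $r^{\theta+\zeta}$ at that level is $\gtrsim(\zeta-\xi)H$.

For $0<\eta\le\beta/K$, put $J_\eta=[\theta-\eta/2,\theta-\eta/4]\subset J$. Call a post at a level in $(u,n_{k_1}]$ *$\eta$-exposed* if its downward rays with slopes in $J_\eta$ are regular down to level $u$ and have feet at most $\eta/\sqrt K$.

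**(C)** *If two $\eta$-exposed posts are at different levels, then the higher one absorbs the lower one over $J_\eta$ with precision $\epsilon|J_\eta|$. In particular, they are not equivalent.*

Indeed, by (A) with $n=u$ and $\gamma=\beta$, all these rays remain regular down to level $y_0$. Rays of equal slope from the two posts are at distance $\lesssim\eta H/\sqrt K$ at level $u$, and hence at level $y_0$. Changing the slope of the ray from the higher post by $\epsilon|J_\eta|$ moves it by a distance $\gtrsim\epsilon\eta H$ at level $y_0$. This gives the absorption, and the last assertion follows from Lemma 4.1.

Consider the $3d+1$ posts $p_k$ with $k_0+2\le k\le k_1$. Either at least $d+1$ of them are left posts, or at least $2d+1$ are right posts.

**Case IIa: At least $d+1$ left posts.**

Put $\eta=\beta_N/K$. For each of these posts, (2) gives $\xi_k\le\alpha_N\le\eta/K^2$. By (A) with $\gamma=\beta_N$, the downward rays from $p_k$ with slopes in $J_\eta$ are regular down to level $u$. By (B), their feet are $\lesssim\eta/K^2$. So all these posts are $\eta$-exposed. Two of them are equivalent, which contradicts (C). Hence this case does not occur.

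**Case IIb: At least $2d+1$ right posts.**

Put $\eta_0=\beta/K$. Let $k$ be the index of one of these posts, and let $0<\eta\le\eta_0$. Among the lines of slope $\theta-\eta$ through the right posts at levels in $[u,n_k]$, let $z_k^\eta$ be the leftmost. Let $v_k^\eta$ be one of these posts lying on it. At and below $v_k^\eta$ this line is to the right of $r^*$, so it is admissible from level $u$ up to $v_k^\eta$.

We claim that
$$z_k^\eta\ \text{ has a foot }\ \lesssim\xi_k+\eta/K^2.\tag{4}$$
Note that $\xi_k\le\beta/K^3=\eta_0/K^2$ by (2). If $z_k^\eta(u)\le r^{\theta+\xi_k}(u)$, then the foot lies in $[\alpha_N,\xi_k]$. Otherwise $z_k^\eta$ meets $r^{\theta+\xi_k}$ at some level $n\le n_k$, because it passes weakly to the left of $p_k$. On $[u,n]$ it is weakly to the right of this ray and weakly to the left of the right posts. So it is admissible there, and (B) applies. This proves (4), which also shows that $v_k^\eta$ is strictly above level $u$.

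The downward rays from $v_k^\eta$ with slopes in $(\theta-\eta,\theta]$ lie strictly between $r^*$ and $z_k^\eta$. They are therefore regular down to level $u$, and their feet also satisfy (4).

*A post that persists.* Take $\eta=\eta_0$. The bound in (4) is then $\lesssim\eta_0/K^2$, so every $v_k^{\eta_0}$ is $\eta_0$-exposed. By (C), there are at most $d$ distinct posts among them. Hence three indices give the same post, and there are $k$ and $k'\ge k+2$ with
$$v:=v_k^{\eta_0}=v_{k'}^{\eta_0}.$$

Let $\omega$ be the foot of the downward ray of slope $\theta$ from $v$. The post $v$ is at a level at most $n_k$, so it is to the right of $r^{\theta+\beta_k}$, and so is this downward ray. Together with (2) and (4), this gives
$$K^3\xi_{k'}\le\beta_k\le\omega\lesssim\eta_0/K^2.\tag{5}$$

*The absorbing post.* Now put $\eta=K\omega$, which is less than $\eta_0$ by (5). The downward rays from $v$ with slopes in $[\theta-\eta,\theta]$ are regular down to level $u$. By (1) and (3), their mutual distances at that level are $\lesssim\eta H/K^2=\omega H/K$. Their feet therefore lie in $[\omega,2\omega]$, and $v$ is $\eta$-exposed.

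Let $v'=v_{k'}^\eta$. By (4) and (5), the foot of $z_{k'}^\eta$ is $\lesssim\omega/K$. So $v'$ is $\eta$-exposed too, and $z_{k'}^\eta$ is strictly to the left of the line of slope $\theta-\eta$ through $v$. That line is admissible from level $u$ up to $v$. Hence the right post $v'$ must be at a higher level than $v$.

By (C), the post $v'$ absorbs $v$ over $J'=J_\eta$ with precision $\epsilon|J'|$. By (5), we have $|J'|=\eta/4\ge\alpha_0/4$.

It remains to check freshness. By the definition of $z_{k'}^{\eta_0}$, the line of slope $\theta-\eta_0$ through $v'$ is weakly to the right of $z_{k'}^{\eta_0}$, which passes through $v$. So the downward ray of slope $\theta-\eta_0$ from $v'$ is not regular at the level of $v$. Since $\theta-\eta_0\in J$, the absorption is fresh for $J$. ∎

## 6. Proofs of the Main Results

*Proof of Theorem 1.1.* We derive a contradiction from the Standing Assumption. Let $R=2d(2d+1)+1$, and define constants in decreasing order of the index by
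$$\epsilon_R=\epsilon_0/4,\qquad\epsilon_j=c(\epsilon_{j+1})\,\epsilon_{j+1}\quad(1\le j<R).$$

Start from $J_0=[-\rho,\rho]$ and apply Proposition 5.1 repeatedly. We obtain windows $J_0\supset J_1\supset\dots\supset J_R$ with $|J_j|\ge c(\epsilon_j)|J_{j-1}|$. Over each $J_j$ with $j\ge1$ there is an absorption of precision $\kappa_j=\epsilon_j|J_j|$ that is fresh for $J_{j-1}$. The choice of constants gives $\kappa_1\le\kappa_2\le\dots\le\kappa_R$.

Two of these absorptions, with indices $i<j$, have the same type. The first is also an absorption over $J_{j-1}$ with precision $\kappa_j$. The second is over $J_j$ and is fresh for $J_{j-1}$. Since $\kappa_j\le\epsilon_0|J_j|/4$, this contradicts Lemma 4.2. ∎

*Proof of Corollary 1.2.* By Theorem 1.1, there are parameters $t_j\downarrow0$ and periodic orbits $(x_n^{(j)})_{n\ge0}$ of $T_{t_j}$. Suppose that infinitely many of these orbits fail to be $\epsilon$-dense. After passing to a subsequence, they all miss one open arc $U$, and $x_n^{(j)}$ converges to a point $x_n$ for every $n$. Each $x_{n+1}$ is a one-sided limit of $T$ at $x_n$, and no $x_n$ lies in $U$. This contradicts minimality. ∎

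## References

[AMPS26] D. Aulicino, H. Masur, H. Pan, and W. Su, *Counting saddle connections on hyperelliptic translation surfaces with a slit*, arXiv:2601.15993 (2026).

[BGT21] A. Boulanger, S. Ghazouani, and G. Tahar, *Closed geodesics in dilation surfaces*, arXiv:2110.06061 (2021).

[Car92] C. R. Carroll, *Rokhlin towers and $C^r$ closing for flows on $T^2$*, Ergodic Theory Dynam. Systems **12** (1992).

[Den32] A. Denjoy, *Sur les courbes définies par les équations différentielles à la surface du tore*, J. Math. Pures Appl. **11** (1932).

[GP09] C. Gutierrez and B. Pires, *On $C^r$-closing for flows on orientable and non-orientable 2-manifolds*, Bull. Braz. Math. Soc. **40** (2009).

[Gut00] C. Gutierrez, *On $C^r$-closing for flows on 2-manifolds*, Nonlinearity **13** (2000).

[Mas86] H. Masur, *Closed trajectories for quadratic differentials with an application to billiards*, Duke Math. J. **53** (1986).

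[MMY12] S. Marmi, P. Moussa, and J.-C. Yoccoz, *Linearization of generalized interval exchange maps*, Ann. of Math. (2) **176** (2012).

[NPS20] D.-M. Nguyen, H. Pan, and W. Su, *Existence of closed geodesics through a regular point on translation surfaces*, Math. Ann. **376** (2020).

[Pei62] M. M. Peixoto, *Structural stability on two-dimensional manifolds*, Topology **1** (1962).

[Smi00] J. Smillie, *The dynamics of billiard flows in rational polygons*, in Dynamical Systems, Ergodic Theory and Applications, Encyclopaedia Math. Sci., vol. 100, Springer, 2000.

[Vor05] Ya. Vorobets, *Periodic geodesics on generic translation surfaces*, in Algebraic and Topological Dynamics, Contemp. Math., vol. 385, Amer. Math. Soc., 2005.
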